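\documentclass[reqno, a4paper, 11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[hmargin=2.7cm, vmargin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ep}{\epsilon}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\hs}{\mathbb{R}^{N+1}_+}
\newcommand{\hh}{\hat{h}}
\newcommand{\bg}{\bar{g}}
\newcommand{\pa}{\partial}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{On minimizers and non-compactness in the fractional Yamabe problem}
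\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fractional Yamabe problem of order $2s$ on asymptotically hyperbolic manifolds whose scalar curvature is at least that of the hyperbolic space.
For $s<1/2$ and every boundary dimension $N\ge2$, we prove that the fractional Yamabe invariant is attained, and that it is strictly smaller than that of the sphere unless the manifold is the hyperbolic space.
For $s>1/2$ both assertions fail, even when the scalar curvature is constant, and the solution set can be non-compact in every dimension $N\ge4$.
\end{abstract}

\allowdisplaybreaks
\tableofcontents

\section{Introduction}
Let $(X^{N+1},g^+)$, $N\ge2$, be a connected asymptotically hyperbolic (A.H.) manifold, $(M^N,[\hh])$ its conformal infinity, and $P^s_{\hh}$ the fractional conformal Laplacian of order $2s\in(0,2)$ defined in \cite{GZ}.
This paper deals with the fractional Yamabe equation
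\begin{equation}\label{eq_yamabe}
P^s_{\hh}u=cu^{\frac{N+2s}{N-2s}},\qquad u>0\quad\text{on }(M,\hh),
\end{equation}
and with the associated invariant
\[
\mu^s(M)=\inf_{u>0}\frac{\int_MuP^s_{\hh}u\,dv_{\hh}}{\big(\int_Mu^{\frac{2N}{N-2s}}dv_{\hh}\big)^{\frac{N-2s}{N}}}.
\]
As is customary in this problem, we impose the spectral condition
\begin{equation}\label{eq_spec}
\lambda_1(-\Delta_{g^+})>\frac{N^2}{4}-s^2.
\end{equation}
Our only hypothesis on the curvature is
\begin{equation}\label{eq_scal}
R_{g^+}\ge-N(N+1).
\end{equation}

Gonz\'alez and Qing \cite{GQ}, who posed the problem, showed that $\mu^s(M)\le\mu^s(S^N)$, and that a minimizer exists when the inequality is strict.
In the classical Yamabe problem, Aubin \cite{Au} and Schoen \cite{Sc} proved that it is strict except on the sphere.
Whether their theorem has a fractional counterpart is the basic question of the subject.
Local test functions \cite{GQ,GW,KMW1} give the strict inequality in three situations: $s<1/2$ and the mean curvature of $M$ is negative somewhere; $N\ge4$ and $M$ is not umbilic; $N>4+2s$ and $M$ is umbilic but not locally conformally flat.
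The last two require decay conditions on $R_{g^+}+N(N+1)$.

The known global results concern Poincar\'e--Einstein manifolds.
For those with a locally conformally flat boundary, Kim, Musso and Wei \cite{KMW1} reduced the strict inequality to a positive mass conjecture, which Almaraz, de Lima and Wang \cite{ALW} recast in terms of weighted manifolds.
Mayer and Ndiaye \cite{MN} found solutions, not necessarily minimizing, by a topological argument.
The volume comparison of Wang and Zhou \cite{WZ} gives the strict inequality when the boundary has nonnegative Yamabe type.

\medskip
The second basic question is whether the solution set of \eqref{eq_yamabe} is compact.
In the classical problem this holds for $N\le24$ \cite{KMS} and fails in large dimensions \cite{Br2}.
In the fractional problem, Choi and Kim \cite{CK} constructed blowing-up solutions to small perturbations of \eqref{eq_yamabe}.
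They stressed the influence of the interior of $X$, and asked about the special role of the order $s=1/2$.
For the unperturbed equation, Kim, Musso and Wei obtained non-compact examples for $N\ge24$ or $N\ge25$, depending on $s$ \cite{KMW2}, and a compactness theorem for nowhere umbilic boundaries \cite{KMW3}.

\medskip
Our purpose is to study both questions under \eqref{eq_scal}, without the Einstein equation.
This class is large.
The interior of every compact Riemannian manifold with boundary carries a unique complete conformal metric of scalar curvature $-N(N+1)$, its \emph{singular Yamabe metric}.
For this metric and $s=1/2$, equation \eqref{eq_yamabe} is Escobar's boundary Yamabe problem \cite{Es,Ma,Al,Ch}, which we do not revisit.
We find that the answers are opposite on the two sides of $s=1/2$.
Below it, the Aubin--Schoen theorem holds in full.

\begin{thm}\label{thm_1}
Let $N\ge2$ and $s\in(0,1/2)$, and assume \eqref{eq_spec} and \eqref{eq_scal}. Then
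\[\mu^s(M)<\mu^s(S^N)\]
unless $(X,g^+)$ is isometric to the hyperbolic space.
In all cases $\mu^s(M)$ is attained by a solution of \eqref{eq_yamabe}.
\end{thm}

\noindent Above $s=1/2$ the theorem fails in every dimension.

\begin{thm}\label{thm_2}
Let $N\ge2$ and $s\in(1/2,1)$.
There is an A.H. manifold, different from the hyperbolic space, which satisfies \eqref{eq_spec} and $R_{g^+}\equiv-N(N+1)$, has the round sphere as its conformal infinity, and for which
\[\mu^s(M)=\mu^s(S^N)\quad\text{and}\quad\mu^s(M)\text{ is not attained}.\]
\end{thm}

\noindent Compactness fails as well, already in low dimensions.

\begin{thm}\label{thm_3}
Let $N\ge4$ and $s\in(1/2,1)$.
There is an A.H. manifold, different from the hyperbolic space, which satisfies \eqref{eq_spec} and $R_{g^+}\equiv-N(N+1)$, has the round sphere as its conformal infinity, and on which \eqref{eq_yamabe} with $c=1$ has solutions $u_j$ such that $\max_Mu_j\to\infty$.
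The Yamabe quotient of each $u_j$ is smaller than $\mu^s(S^N)$.
\end{thm}

\noindent For comparison, when $N=4$ compactness holds both in Escobar's problem \cite{KMW4} and in the classical one, which correspond to the two ends of the interval $(1/2,1)$.

\medskip
The main difficulty in Theorem \ref{thm_1} is that \eqref{eq_scal} is an inequality, while the energy of a bubble is not stationary under changes of $g^+$.
We show that it becomes stationary after adding $\int_XV(R_{g^+}+N(N+1))$ for an explicit positive function $V$ (Lemma \ref{lemma_mult}).
Next we look at a boundary point where the deviation of $g^+$ from the hyperbolic metric vanishes to the lowest order.
If this order is less than $(N-2s)/2$, the leading term is so simple that the second variation can be estimated for all orders and dimensions at once.
The correction to the bubble is of the type used in \cite{Ma,Al,KMW1}.

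Otherwise we use Schoen's gluing construction, with a mass defined at points of finite vanishing order as in Brendle \cite{Br1}.
The mass is that of the weighted conformal Laplacian of Case and Chang \cite{CC}, and is related to the invariant of \cite{ALW}.
We determine its sign from Lohkamp's compactification \cite{Lo} and an obstruction for over-torical bands.
For $N\le6$ this obstruction is classical.
For $N\ge7$ we rely on Gromov's width inequality in all dimensions \cite{Gr,SY2,Bi}.

The manifold in Theorem \ref{thm_2} is a ball with two thin handles.
The handles enlarge the singular Yamabe metric, and this changes the energy by a term with the sign of $s^2-1/4$.
The outcome resembles the Rossi spheres in CR geometry \cite{CMY2}.
To get Theorem \ref{thm_3}, we superpose a sequence of small perturbations on this example, a device taken from \cite{AM,Br2}.

\bigskip\noindent\textbf{Notations.}

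\noindent - We always have $s\ne1/2$, and we set
\[m=1-2s,\quad k=\frac{N-2s}{2},\quad\lambda=\frac{N^2}{4}-s^2,\quad a=N+m=2k+1,\quad c_*=\frac{k}{2a},\quad p=\frac{N+2s}{N-2s}.\]

\noindent - $\cR=\cR_{g^+}=R_{g^+}+N(N+1)$, and $\hy=\hy^{N+1}$ is the hyperbolic space.

\noindent - Points of $\hs$ are written $z=(x,t)$, $B^+_r$ is the half ball $\{|z|<r\}$, and $\Gamma(z)=|z|^{-2k}$.

\noindent - $\chi_r(z)=\chi_1(z/r)$ is a radial cut-off function, equal to $1$ on $B_r^+$ and to $0$ outside $B^+_{2r}$.

\noindent - The mean curvature of a boundary is the divergence of its outward unit normal $\nu$.

\noindent - In estimates, $C$ and $c$ are positive constants whose values may vary.

\section{Preliminaries}
This section collects the known results on which the proofs rely.

\subsection{The extension problem}
Let $\rho$ be the geodesic defining function of $\hh$, so that $\bg=\rho^2g^+=d\rho^2+h_\rho$ near $M$.
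We allow $\bg$ to be smooth up to $M$, or to have the regularity of a singular Yamabe metric described in the next subsection.
In both cases $h_\rho$ is of class $C^N$ up to $M$.
If $H$ is the mean curvature of $M$ in $(\overline X,\bg)$, then $\cR=-2NH\rho+O(\rho^2)$.
When $s>1/2$ we assume $H=0$, which is automatic if $\cR\equiv0$.

Let $H^1$ be the space with the norm $\|U\|^2=\int_X\rho^m(|\nabla U|^2_{\bg}+U^2)dv_{\bg}$. On it we consider
\[
\ce(U)=\int_X\big(\rho^m|\nabla U|^2_{\bg}+E(\rho)U^2\big)dv_{\bg},\qquad E(\rho)=\rho^{k-N-1}(-\Delta_{g^+}-\lambda)\rho^k .
\]
Near $M$ one has $E(\rho)=-k\rho^{m-1}\pa_\rho\log\sqrt{\det h_\rho}$.
By Chang and Gonz\'alez \cite{CG}, $P^s_{\hh}$ is the Dirichlet-to-Neumann operator of the form $\kappa_s\ce$, where $\kappa_s>0$ depends only on $s$.
We use only this description; see \cite{CMY1} for the scattering theory of singular Yamabe metrics.
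Put $S=\mu^s(S^N)/\kappa_s$ and define the deficit
\[\cd(U)=\ce(U)-S\|U\|^2_{L^{p+1}(M)}.\]

\begin{prop}[\cite{GQ,Ca}; see also {\cite[Section 1]{KMW1}}]\label{prop_known}
Assume \eqref{eq_spec}.
\begin{enumerate}
\item $\mu^s(M)=\kappa_s\inf\{\ce(U):\|U\|_{L^{p+1}(M)}=1\}$. If $\mu^s(M)>0$, then $\ce$ is coercive on $H^1$.
\item If $U_i\rightharpoonup0$ in $H^1$, then $\liminf\cd(U_i)\ge0$.
\item If $\cd(U)<0$ for some $U$, then $\mu^s(M)$ is attained. Nontrivial nonnegative weak solutions of $P^s_{\hh}u=cu^p$ are continuous and positive.
\end{enumerate}
\end{prop}

From now on we associate to $U$ the function $u=\rho^kU$ on $X$. For smooth $U$, integration by parts gives
\begin{equation}\label{eq_ren}
\ce(U)=\lim_{\ep\to0}\bigg[\int_{\{\rho>\ep\}}\big(|\nabla u|^2-\lambda u^2\big)+k\int_{\{\rho=\ep\}}u^2\bigg],
\end{equation}
where the right-hand side is computed with $g^+$.
Replacing $\rho$ by $e^\phi\rho$, with $u$ fixed, changes the integrand of $\ce$ by the divergence of $-ku^2\nabla\phi$, whose flux through $\{\rho=\ep\}$ is $O(\ep^m|\pa_\rho\phi|)$.
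Hence any defining function $e^\phi\rho$ with $\phi\in C^2(\overline X)$ may be used, provided that $\pa_\rho\phi=0$ on $M$ when $s>1/2$.

\subsection{Singular Yamabe metrics}\label{subsec_sy}
Let $g$ be an A.H. metric with a smooth compactification.
The singular Yamabe metric in its conformal class is $\tilde g=f^{4/(N-1)}g$, where $f$ is the unique positive solution of
\begin{equation}\label{eq_sy}
\Delta_gf=\frac{N-1}{4N}\cR_gf+\frac{N^2-1}{4}\Big(f^{\frac{N+3}{N-1}}-f\Big),\qquad f\to1\text{ at }M.
\end{equation}
The function $f$ has an expansion at $M$ whose first possibly non-smooth term is $\rho^{N+1}\log\rho$.
This term and all the previous ones are locally determined, and $f$ is smooth up to $M$ if the logarithmic term vanishes \cite{AMc,ACF}.
For $v=fu$, a direct computation using \eqref{eq_sy} gives
\begin{equation}\label{eq_conf}
\begin{gathered}
\big(|\nabla u|^2_{\tilde g}-\lambda u^2\big)dv_{\tilde g}=\big(|\nabla v|_g^2-\lambda v^2+qv^2-\dv_g(v^2\nabla\log f)\big)dv_g,\\
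q=\frac{N-1}{4N}\cR_g+\Big(s^2-\frac14\Big)\Big(f^{\frac4{N-1}}-1\Big).
\end{gathered}
\end{equation}
If $f=1+O(\rho^2)$, the flux of the divergence term and the change of the boundary term in \eqref{eq_ren} are both $O(\ep^{2-2s})$, so they disappear in the limit.

\subsection{The bubbles}\label{subsec_bubble}
Let $w=(1+|x|^2)^{-k}$ and let $W$ be its $s$-harmonic extension.
Then $\dv(t^m\nabla W)=0$ in $\hs$, $-t^m\pa_tW=b_0w^p$ on $\mr^N$ for some $b_0>0$, and $W$ has zero deficit in the half space.
We write $W_\delta=\delta^{-k}W(\cdot/\delta)$, and rescale other functions in the same way.

The function $\Phi=t^kW$ depends only on the hyperbolic distance $r$ from $(0,1)$, and
\[\Phi''+N\coth r\,\Phi'+\lambda\Phi=0.\]
In the variable $\zeta=1/\cosh r=2t/(1+|z|^2)$ this equation has the exponents $k$ and $k+2s$ at $\zeta=0$. Therefore
\begin{equation}\label{eq_W}
W=(1+|z|^2)^{-k}F(\zeta),
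\end{equation}
where $F$ is smooth and positive on $(0,1]$, and $F=F_0(\zeta^2)+\zeta^{2s}F_1(\zeta^2)$ near $0$, with $F_0,F_1$ analytic and $F_0(0)=1$.
In particular, $\Phi$ is comparable to $e^{-kr}$ and $\Phi'/\Phi\to-k$. Set
\[
\omega(U)=t^m|\nabla U|^2+\begin{cases}t^{m-1}|z|^{-1}U^2&\text{if }s<1/2,\\ t^m|z|^{-2}U^2&\text{if }s>1/2.\end{cases}
\]
It follows from \eqref{eq_W} that $\omega(W)$ is integrable and that, for $R\ge1$ and $r>0$,
\begin{equation}\label{eq_decay}
\int_{|z|>R}\omega(W)\le CR^{-2k},\qquad\lim_{\delta\to0}\int_{|z|>r}\omega\big(\delta^{-k}W_\delta-\Gamma\big)=0.
\end{equation}

For $y\in\hy$ let $\Phi_y=\Phi(\mathrm{dist}(y,\cdot))$, and let $\ce_\hy[u]$ and $\cd_\hy[u]$ be the energy \eqref{eq_ren} and the deficit on $\hy$.
The stability theorem of Chen, Frank and Weth \cite{CFW} says that every finite energy solution of $\Delta u_0+\lambda u_0=0$ on $\hy$ can be written as
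\begin{equation}\label{eq_CFW}
u_0=\alpha\Phi_y+u_1\quad\text{with }\alpha\in\mr,\ y\in\hy\text{ and }\ce_\hy[u_1]\le C\cd_\hy[u_0].
\end{equation}

\subsection{Over-torical bands}
A \emph{band} is a compact connected manifold $Y^{n+1}$ whose boundary is divided into two nonempty unions of components $\pa_\pm Y$.
An oriented band is \emph{over-torical} if there is a continuous map $Y\to\mathbb T^n$ which has nonzero degree on $\pa_-Y$.
A non-orientable band is called over-torical if its orientation cover is.

\begin{lemma}\label{lemma_band}
An over-torical band $Y^{N+1}$ carries no smooth metric $g$ and function $\fh$ such that
\[R_g+\frac{N+1}{N}\fh^2-2|\nabla\fh|>0\ \text{ in }Y,\qquad H_g>\pm\fh\ \text{ on }\pa_\pm Y.\]
\end{lemma}

\noindent For $N\le6$ this is the standard consequence of Gromov's $\mu$-bubble method; see \cite{Ra}.
Appendix \ref{sec_app} derives it in all dimensions from the width inequality.

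\section{Setting for the problem}
\subsection{The local Lagrangian}\label{subsec_lag}
Given $\sigma\in M$, take normal coordinates of $\hh$ at $\sigma$ and replace $x_1$ by $\int_0^{x_1}\sqrt{\det\hh}\,dx_1$.
In the new coordinates $\det\hh=1$.
They differ from the old ones by $O(|x|^3)$ in general, by $O(|x|^4)$ if $\Ric_{\hh}(\sigma)=0$, and not at all if $\hh$ is flat near $\sigma$.
With $t=\rho$, we have on some half ball $B^+_{2r_0}$
\[g^+=t^{-2}\big(dt^2+h_{ij}dx_idx_j\big),\qquad h=e^{A},\qquad\tau:=\tfrac12\tr A,\]
where $A(z)$ is a symmetric matrix.
It is \emph{normalized}, by which we mean that $\tau=0$ on $\{t=0\}$, and also $\tau_t=0$ there if $s>1/2$.
We say that $A$ \emph{vanishes to order} $d\in\mathbb N$ if $|\pa^jA|\le C|z|^{d-j}$ for $j=0,1,2$.

Since $\cR=t^2R_{\bg}+2Nt\tau_t$, the integrand of $\ce(U)+\int t^{2k}\cv\,\cR\,dv_{g^+}$ with respect to $dz$ is
\begin{equation}\label{eq_F}
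\cf_A(U,\cv)=e^\tau t^m\Big[U_t^2+h^{ij}\pa_iU\pa_jU+\cv\Big(R_h-\tfrac14|\pa_th|_h^2-2\tau_{tt}-\tau_t^2\Big)+\frac{\tau_t}{t}\big(2N\cv-kU^2\big)\Big].
\end{equation}
Here $R_h$ is the scalar curvature of the slices $\{t=\text{const}\}$.
Let $\cf'_A$ be the part of $\cf_A$ which is linear in $A$.
If $A$ vanishes to order $d$ and $|\cv|\le CU^2$, then
\begin{equation}\label{eq_rem}
|\cf_A-\cf_0|\le C|z|^d\omega(U),\qquad|\cf_A-\cf_0-\cf'_A|\le C|z|^{2d}\omega(U).
\end{equation}
For $s>1/2$ we have used $|\tau_t|\le Ct|z|^{d-2}$.

\subsection{The multiplier}
Define a radial function on $\hy$ by
\[
V(r)=\frac{\cosh r}{2N}\int_r^\infty\frac{\sinh r'}{\cosh^2r'}\big(\Phi'^2+\lambda\Phi^2\big)dr'.
\]
It is smooth and positive, and
\begin{equation}\label{eq_V}
N(V-\coth r\,V')=\tfrac12\big(\Phi'^2+\lambda\Phi^2\big).
\end{equation}
Since $k^2+\lambda=kN$, we have $V/\Phi^2\to c_*$ as $r\to\infty$.
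Put $\cv=t^{-2k}V$ and $\cv_\delta=\delta^{-2k}\cv(\cdot/\delta)$.
Then $\cv+t|\nabla\cv|\le CW^2$, and $\delta^{-2k}\cv_\delta\to c_*\Gamma^2$ uniformly away from the origin.

\begin{lemma}\label{lemma_mult}
If $A\in C^2_c(\overline{\hs})$ is normalized, then $\int\cf'_A(W_\delta,\cv_\delta)\,dz=0$.
If in addition $A=0$ near the origin, then $\int\cf'_A(\Gamma,c_*\Gamma^2)\,dz=0$.
\end{lemma}
\begin{proof}
We may take $\delta=1$.
Under a compactly supported variation $\dot g$ of the hyperbolic metric $g$, the first variation of $\int(|\nabla\Phi|^2-\lambda\Phi^2+V\cR)\,dv$ is $\int\langle\mathcal T,\dot g\rangle$, where
\[\mathcal T=\nabla^2V-(\Delta V)g+NVg-d\Phi\otimes d\Phi+\tfrac12\big(|\nabla\Phi|^2-\lambda\Phi^2\big)g.\]
Equation \eqref{eq_V} says that $\mathcal T(\pa_r,\pa_r)=0$, so $\mathcal T=\beta(r)(g-dr^2)$ by symmetry.
The identities $\Ric=-Ng$ and $\Delta\Phi+\lambda\Phi=0$ give $\dv\mathcal T=0$.
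But $\dv\mathcal T=-N\beta\coth r\,dr$. Hence $\mathcal T=0$.

Consequently, when $\cf'_A$ is integrated by parts on $\{t>\ep\}$, only terms on $\{t=\ep\}$ remain.
In $\cf'_A$ the $t$-derivatives of $A$ appear only through $\tau$, so these terms are $O(\ep^m|\tau_t|+\ep^{m-1}|\tau|)$.
They tend to $0$ because $A$ is normalized.
The second assertion follows from \eqref{eq_decay} on letting $\delta\to0$.
\end{proof}

\section{The renormalized energy}\label{sec_mass}
In this section $s<1/2$, that is, $m>0$.
For an A.H. metric $g$, with no assumption on its curvature, we set
\[\cl_g(U)=\ce_g(U)+c_*\int_X\cR_gu^2dv_g.\]
We shall use the identity $c_*\cR_g-\lambda=c_*(R_g+m(m-1))$.

\subsection{A quadratic form on bands}
\begin{lemma}\label{lemma_form}
On an over-torical band $(Y^{N+1},g)$, the form
\[
\mathcal B(u)=\int_Y\Big(|\nabla u|^2+c_*\big(R_g+m(m-1)\big)u^2\Big)+2c_*\sum_\pm\int_{\pa_\pm Y}(H_g\pm m)u^2
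\]
is not positive definite.
\end{lemma}
\begin{proof}
Suppose it is. It remains so after the boundary coefficients are slightly lowered, and the first eigenfunction $u=e^{k\phi}$ of the new form satisfies
\[\Theta:=R_g+m(m-1)-\frac{\Delta u}{c_*u}>0\ \text{ in }Y,\qquad H_g+a\pa_\nu\phi>\mp m\ \text{ on }\pa_\pm Y.\]
Put $\hat g=e^{2a\phi/N}g$ and $\fh=-me^{-a\phi/N}$.
The boundary inequalities say that $H_{\hat g}>\pm\fh$. Moreover
\[e^{2a\phi/N}R_{\hat g}=R_g-2a\Delta\phi-\frac{N-1}{N}a^2|\nabla\phi|^2,\qquad\frac{\Delta u}{c_*u}=2a\Delta\phi+a(a-1)|\nabla\phi|^2.\]
Using $a=N+m$, we obtain
\begin{equation}\label{eq_square}
e^{2a\phi/N}\Big(R_{\hat g}+\frac{N+1}{N}\fh^2-2|\nabla\fh|_{\hat g}\Big)=\Theta+\frac{ma}{N}\big(|\nabla\phi|-1\big)^2>0.
\end{equation}
This contradicts Lemma \ref{lemma_band}.
\end{proof}

\subsection{Definition and sign of the renormalized energy}
Fix a point $\sigma$ at which $A$ vanishes to an order $d>k$.
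The radial Hardy inequality bounds $\int t^m|z|^{-2}\varphi^2$ by $C\|\varphi\|^2$.
Integrating $t^{m-1}|z|^{-1}\varphi^2$ by parts in $t$, we then get
\begin{equation}\label{eq_hardy}
\int_{B^+_{r_0}}\omega(\varphi)\le C\|\varphi\|^2\quad\text{for }\varphi\in H^1.
\end{equation}
In particular, functions vanishing near $\sigma$ are dense in $H^1$.
Let $\mathcal H$ be the Hilbert space of functions $U=\alpha\chi_{r_0}\Gamma+\varphi$, with squared norm $\alpha^2+\|\varphi\|^2$.

Suppose first that $A=0$ near $\sigma$. If $\varphi$ vanishes near $\sigma$, the quantity
\[\cm_g(U)=\cl_g(U;X\setminus B^+_r)-\alpha^2\int_{|z|>r}t^m|\nabla\Gamma|^2dz\]
does not depend on small $r$. The first term means that the integrals are restricted to $X\setminus B_r^+$.
Since $\dv(t^m\nabla\Gamma)=0$ and $t^m\pa_t\Gamma=0$ on $\{t=0\}$ away from the origin, $\cm_g$ extends to a bounded quadratic form on $\mathcal H$.

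In general, let $g_r$ be the metric obtained on replacing $A$ by $A_r=(1-\chi_r)A$. For small $r'<r$,
\[\cm_{g_r}(U)-\cm_{g_{r'}}(U)=\int_{B^+_{2r}}\big(\cf_{A_r}-\cf_{A_{r'}}\big)(U,c_*U^2)\,dz.\]
Note that $\int_{B_{2r}^+}|z|^{2d}\omega(\Gamma)=Cr^{2d-2k}$.
By Lemma \ref{lemma_mult}, \eqref{eq_rem} and \eqref{eq_hardy}, the difference is
\[O\big(r^{2d-2k}\alpha^2+r^{d-k}|\alpha|\|\varphi\|+r^d\|\varphi\|^2\big).\]
Thus the forms $\cm_{g_r}$ converge in norm to a form $\cm_g$ on $\mathcal H$, whose restriction to $H^1$ is $\cl_g$.

\begin{lemma}\label{lemma_noncoercive}
The form $\cm_g$ is not coercive on $\mathcal H$.
\end{lemma}
\begin{proof}
Coercivity is an open condition, so we may assume that $A=0$ near $\sigma$.

\medskip\noindent\textsc{Step 1.}
The inversion $z'=z/|z|^2$ is an isometry of the hyperbolic metric.
Choose a defining function $\rho'$ on $\overline X\setminus\{\sigma\}$ which equals $t'=t/|z|^2$ near $\sigma$.
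With the metric $\rho'^2g$, this manifold is the union of a compact set $X_0$ and a Euclidean end $\{|z'|>R_0\}$, on which $\rho'=t'$.
In terms of $U'=\rho'^{-k}u$, the form $\cl_g$ becomes
\[\cl'(U')=\int\big(\rho'^m|\nabla U'|^2+q'U'^2\big),\qquad q'=O(\rho'^{m-1}),\quad q'=0\text{ outside }X_0.\]
The equality $U=\alpha\Gamma$ holds near $\sigma$ exactly when $U'=\alpha$ near infinity.
In that case $\cl'(U')=\cm_g(U)$.
Indeed, the two integrands differ by a divergence, whose flux through the half sphere $\{|z|=r\}$ is
$\alpha^2\int t^m\Gamma\pa_\nu\Gamma=\alpha^2\int_{|z|>r}t^m|\nabla\Gamma|^2$.

\medskip\noindent\textsc{Step 2.}
For large $j$, remove the set $\{\rho'<1/j\}$ and the part of the end outside $[-j,j]^N\times[0,j]$, and identify the opposite lateral faces of this box.
The result is a band $Y_j$ with $\pa_+Y_j=\{\rho'=1/j\}$ and $\pa_-Y_j=\{t'=j\}$.
It is over-torical: compose $x'$ with a degree one map of the torus which is constant on $\{|x'|\le R_0\}$, and extend by that constant to $X_0$.
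If $Y_j$ is not orientable, its orientation cover is trivial over the end; we use this map on one sheet and the constant everywhere else.

We apply Lemma \ref{lemma_form} to $(Y_j,g)$.
The substitution $u=\rho'^kU'$ adds $k\pa_\nu\log\rho'$ to the boundary coefficients.
On $\pa_\pm Y_j$ we have $H_g=\pm N$ and $\pa_\nu\log\rho'=\mp1$, up to errors $O(1/j)$ which occur only in $X_0$.
As $2c_*(N+m)=k$, the main terms cancel. Hence there are $U_j\ne0$ with
\begin{equation}\label{eq_Uj}
\int_{Y_j}\big(\rho'^m|\nabla U_j|^2+q'U_j^2\big)\le Cj^{-m}\int_{X_0\cap\pa_+Y_j}U_j^2.
\end{equation}

\medskip\noindent\textsc{Step 3.}
Normalize $\int_{Y_j}\rho'^m|\nabla U_j|^2+\int_{Y_j\cap X_0}U_j^2=1$.
Since $t^{-m}$ is integrable at $0$, the integrals of $U_j^2$ over $X_0\cap\{\rho'=t\}$ are bounded uniformly in $j$ and in small $t\ge1/j$.
So the right-hand side of \eqref{eq_Uj} tends to $0$.
Along a subsequence $U_j$ converges weakly, on compact subsets of $X$, to some $U'$.
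Since $t^{m-1}$ is also integrable at $0$, Rellich's theorem gives the convergence of $\int q'U_j^2$ and $\int_{X_0}U_j^2$.
It follows that $\cl'(U')\le0$.
Also $U'\not\equiv0$ on $X_0$, for otherwise the left-hand side of \eqref{eq_Uj} would tend to $1$.

Let $\alpha_R$ be the mean of $U'$ on $\{R<|z'|<2R\}$ with the weight $t'^m$.
Put $U'_R=\alpha_R+\chi_R(z')(U'-\alpha_R)$ on the end and $U'_R=U'$ on $X_0$.
By the weighted Poincar\'e inequality, $\cl'(U'_R)\to\cl'(U')\le0$ as $R\to\infty$.
These functions are constant near infinity, and have the same nonzero restriction to $X_0$.
By Step 1, $\cm_g$ is not coercive.
\end{proof}

We now bring in the curvature hypothesis.

\begin{prop}\label{prop_mass}
Suppose that $g=g^+$ satisfies \eqref{eq_scal}, that $\ce$ is coercive, and that $(X,g)$ is not the hyperbolic space.
Then there is $U\in\mathcal H$, equal to $\Gamma$ near $\sigma$, such that
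\[\cm_g(U)<c_*\int_X\cR u^2dv_g\in[0,\infty].\]
\end{prop}
\begin{proof}
Since $\cl_g\ge\ce$, the form $\cm_g$ has a minimizer $G$ on $\{\alpha=1\}$, and $\cm_g(\alpha G+\varphi)=\alpha^2\cm_g(G)+\cl_g(\varphi)$.
Lemma \ref{lemma_noncoercive} gives $\cm_g(G)\le0$.
By density and Fatou's lemma, it suffices to prove the strict inequality for $G$.
So we set $u=\rho^kG$, assume that $\cm_g(G)=0$ and $\cR u^2\equiv0$, and show that $X=\hy$.

The function $u$ is smooth in $X$ and solves $\Delta u+\lambda u=0$.
Let $\dot g$ have compact support in $X$.
The minimum of $\cm_{g+\ep\dot g}$ on $\{\alpha=1\}$ is $\cm_{g+\ep\dot g}(G)+O(\ep^2)$.
By Lemma \ref{lemma_noncoercive}, it is nonpositive for both signs of $\ep$.
So the first variation vanishes, which means that
\begin{equation}\label{eq_EL}
c_*u^2\Ric=c_*\nabla^2(u^2)-du\otimes du+\frac1{2a}\big(|\nabla u|^2-\lambda u^2\big)g.
\end{equation}
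The trace of \eqref{eq_EL} reads $\frac{m}{2a}(|\nabla u|^2-k^2u^2)=0$.
Thus $|\nabla u|=k|u|$, so $u$ has no zeros and $\cR\equiv0$.
Write $|u|=e^{k\phi}$. Then $|\nabla\phi|=1$ and $\Delta\phi=-N$, and \eqref{eq_EL} becomes
\[\Ric=2k(\nabla^2\phi-d\phi\otimes d\phi)-2sg.\]
In particular $\Ric(\nabla\phi,\nabla\phi)=-N$, and Bochner's formula gives $|\nabla^2\phi|^2=N$.
Together with $\Delta\phi=-N$ and $\nabla^2\phi(\nabla\phi,\cdot)=0$, this forces $\nabla^2\phi=-(g-d\phi\otimes d\phi)$.
Therefore $X=\mr\times\Sigma$ and $g=d\phi^2+e^{-2\phi}g_\Sigma$, with $g_\Sigma$ complete.
An A.H. manifold has bounded curvature and positive injectivity radius.
Letting $\phi\to\infty$, we see that $\Sigma$ is flat and simply connected. Hence $X=\hy$.
\end{proof}

\section{Energy expansion}
\subsection{Points of low vanishing order}
In this subsection $s\in(0,1)\setminus\{1/2\}$, and $d$ is an integer with $1\le d<k$.
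In the half space, the deficit of $W+\ep\Psi$ is $\ep^2Q_0(\Psi)+o(\ep^2)$, where $Q_0$ is a bounded quadratic form on the space of finite energy functions.
When $\int_{\mr^N}w^p\Psi=0$, it is given by
\[Q_0(\Psi)=\int_{\hs}t^m|\nabla\Psi|^2-pb_0\int_{\mr^N}w^{p-1}\Psi^2.\]
For a trace-free symmetric matrix $T$, define
\[
Q_T(\Psi)=Q_0(\Psi)+\int_{\hs}t^m\Big[\frac12t^{2d}|T\nabla_xW|^2-2t^d\,T\nabla_xW\cdot\nabla_x\Psi-\frac{d^2}{4}|T|^2t^{2d-2}\cv\Big].
\]
We first evaluate the integrals which occur in it. Put $\gamma(j)=\dfrac{j^2/4-s^2}{j+1}$ and
\[\gamma_1=\gamma(2d),\quad\gamma_2=\gamma(N-2d),\quad I=\int t^{m+2d-2}W^2,\quad I_j=\int t^{m+j}|\nabla_xW|^2.\]

\begin{lemma}\label{lemma_moments}
We have $I_{2d}=2d\gamma_1I$ and
\[
\int t^{m+2d-2}(x\cdot\nabla_xW)^2=\Big(\frac{N^2}{4}+\gamma_1+\gamma_2\Big)I,\qquad
4\int t^{m+2d-2}\cv=\frac{N-2d+4\gamma_1/N}{N+1-2d}\,I.
\]
If $(N,d)=(3,1)$, then also $I_0=I_1=\gamma_2I$.
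\end{lemma}
\begin{proof}
Let $K_s$ be the modified Bessel function, so that $(r\pa_r)^2K_s=(r^2+s^2)K_s$.
For $j>2s$ put $M_j=\int_0^\infty r^{j-1}K_s^2\,dr$, and let $\langle\cdot\rangle$ denote the mean with respect to $r^{j-1}K_s^2\,dr$.
The function $\eta=rK_s'/K_s$ has $\langle\eta\rangle=-j/2$.
Multiplying the equation by $r^{j-1}K_s$ and by $r^jK_s'$ and integrating, we find
\[\langle\eta^2\rangle=\frac{j^2}{2}-s^2-\langle r^2\rangle=s^2+\frac{j+2}{j}\langle r^2\rangle.\]
Hence $M_{j+2}=j\gamma(j)M_j$, and the variance of $\eta$ is $\gamma(j)$.

The Fourier transform of $W$ in $x$ is a constant multiple of $t^sK_s(t|\xi|)K_s(|\xi|)$.
Use $t|\xi|$ and $|\xi|$ as variables.
Up to a common factor, $I=M_{2d}M_{N-2d}$ and $I_j=M_{j+2}M_{N-j}$, which gives the formulas for $I_{2d}$, $I_0$ and $I_1$.
Next, the $L^2$-norm in $x$ of $x\cdot\nabla_xW$ equals that of
$\xi\cdot\nabla_\xi\widehat W=(\eta(t|\xi|)+\eta(|\xi|))\widehat W$.
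With respect to the product measure, the factor in parentheses has mean $-N/2$ and variance $\gamma_1+\gamma_2$.
This proves the first displayed formula.

Finally, apply Lemma \ref{lemma_mult} to $A=\frac2Nt^{2d}\chi_R\,\mathrm{Id}$ and let $R\to\infty$, using \eqref{eq_decay} and $d<k$. We get
\[\int t^{m+2d}|\nabla W|^2-\frac2NI_{2d}-2dkI+4d(N+1-2d)\int t^{m+2d-2}\cv=0.\]
The equation of $W$ gives $\int t^{m+2d}|\nabla W|^2=2d(d-s)I$, and the last formula follows.
\end{proof}

\begin{lemma}\label{lemma_negative}
If $T\ne0$, then $Q_T(\Psi)<0$ for some $\Psi\in C_c^\infty(\overline{\hs})$.
\end{lemma}
\begin{proof}
By density, it is enough to find $\Psi$ of finite energy.
The function $Z=Tx\cdot\nabla_xW$ satisfies
\[\dv(t^m\nabla Z)=2t^mT_{ij}\pa_{ij}W,\qquad-t^m\pa_tZ=pb_0w^{p-1}Z\ \text{ on }\mr^N.\]
Since $\tr T=0$, we have $\int_{\mr^N}w^pZ=0$ and $\int T\nabla_xW\cdot\nabla_xZ\,dx=\int|T\nabla_xW|^2dx$ for each $t$.
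Let $\theta(t)$ be a polynomial of degree $d$. Then $\theta Z$ has finite energy by \eqref{eq_W}.
Integrating by parts and averaging over spheres in $x$, we obtain
\begin{equation}\label{eq_theta}
\frac{Q_T(\theta Z/2)}{|T|^2}=\int t^m\bigg[\frac{(t^d-\theta)^2}{2N}|\nabla_xW|^2+\frac{\theta'^2}{2N(N+2)}(x\cdot\nabla_xW)^2-\frac{d^2}{4}t^{2d-2}\cv\bigg].
\end{equation}
Take $\theta=t^d/2$, and put $n=N+1-2d\ge2$ and $\vartheta=4\gamma_1/N$.
Since $0<\gamma(j)<j/4$ for $j>2s$, we have $\gamma_1+\gamma_2<N/4$ and $0<\vartheta<1$.
By Lemma \ref{lemma_moments}, the right-hand side of \eqref{eq_theta} is $d^2I/16$ times
\[
\frac{\vartheta}{d}+\frac{2}{N(N+2)}\Big(\frac{N^2}{4}+\gamma_1+\gamma_2\Big)-\frac{n-1+\vartheta}{n}
<\Big(\frac\vartheta d+\frac{1-\vartheta}{n}\Big)-\frac{N+3}{2(N+2)}.
\]
If $d\ge2$, the last expression in parentheses is at most $1/2$.
If $d=1$, then $\vartheta<4/(3N)$ and that expression is less than $\frac{7N-8}{3N(N-1)}$.
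This bound equals $5/9<7/12$ for $N=4$, and is less than $1/2$ for $N\ge5$.
The lemma is thus proved unless $(N,d)=(3,1)$.

In the remaining case $s<1/2$, and we take $\theta=(t+1)/2$.
Now the right-hand side of \eqref{eq_theta} is $I/16$ times
\[\frac23(2\gamma_1-\gamma_2)+\frac2{15}\Big(\frac94+\gamma_1+\gamma_2\Big)-\frac12-\frac23\gamma_1.\]
As $\gamma_1=(1-s^2)/3$ and $\gamma_2=(1/4-s^2)/2$, this is $0$.
If $Q_T$ were nonnegative, then $\Psi=(t+1)Z/4$ would minimize it, and would solve $\dv(t^m\nabla\Psi)=t^{m+1}T_{ij}\pa_{ij}W$.
But the left-hand side contains the term $mt^{m-1}Z/4$, which is unbounded as $t\to0$, while all other terms are bounded.
\end{proof}

\begin{prop}\label{prop_local}
Assume \eqref{eq_scal}. Suppose that at $\sigma$ we have
\[A=t^dT+A^{\mathsf W}(x)+o(|z|^d),\]
with the corresponding estimates for two derivatives.
Here $T$ is a symmetric matrix, and $A^{\mathsf W}=0$ unless $d=2$, in which case $A^{\mathsf W}_{ij}=-\frac13\mathsf W_{iljl'}x_lx_{l'}$ for an algebraic Weyl tensor $\mathsf W$.
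If $T$ and $A^{\mathsf W}$ are not both zero, then there are $\phi_\delta\in H^1$ such that $\cd(\phi_\delta)<0$ for small $\delta$, and $|\phi_\delta|^{p+1}dv_{\hh}$ concentrates at $\sigma$ as $\delta\to0$.
\end{prop}
\begin{proof}
For $\Psi\in C_c^\infty(\overline{\hs})$ let $\phi_\delta=\chi_{r_0}(W_\delta+\delta^d\Psi_\delta)$, and put
\[J_\delta=\int_{B^+_{r_0}}t^{2k}\cv_\delta\,\cR\,dv_{g^+}\ge0.\]
By \eqref{eq_decay},
\begin{equation}\label{eq_local}
\cd(\phi_\delta)+J_\delta=\int_{\hs}\cf_{\chi_{r_0}A}(W_\delta+\delta^d\Psi_\delta,\cv_\delta)-S\|W+\delta^d\Psi\|^2_{L^{p+1}(\mr^N)}+O(\delta^{2k}).
\end{equation}
We rescale by $\delta$.
The term of order one vanishes since $W$ is extremal, and the term linear in $A$ and independent of $\Psi$ vanishes by Lemma \ref{lemma_mult}.
As $|z|^{2d}\omega(W)$ is integrable, \eqref{eq_rem} shows that the right-hand side is $O(\delta^{2d})$.
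Its coefficient of $\delta^{2d}$ can be found by dominated convergence.

The matrix $A^{\mathsf W}$ is trace-free and divergence-free, and $A^{\mathsf W}x=0$.
So $\cR=d(N+1-d)(\tr T)t^d+o(|z|^d)$, and \eqref{eq_scal} forces $\tr T\ge0$.
If $\tr T>0$, then $J_\delta\ge c\delta^d$ and we are done.

Let $\tr T=0$.
For a trace-free and divergence-free $A$, the quadratic part of the scalar curvature of $e^A$ is $-\frac14|\nabla_xA|^2$; see \cite{Br2}.
Since $A^{\mathsf W}\nabla_xW=0$, we read off from \eqref{eq_F} that the right-hand side of \eqref{eq_local} is
\[\delta^{2d}\Big(Q_T(\Psi)-\frac14\int t^m\cv|\nabla_xA^{\mathsf W}|^2+o(1)\Big).\]
Choose $\Psi$ by Lemma \ref{lemma_negative} if $T\ne0$, and $\Psi=0$ otherwise.
\end{proof}

\subsection{Points of high vanishing order}
\begin{prop}\label{prop_global}
Let $s<1/2$. Suppose that \eqref{eq_scal} holds, $\ce$ is coercive and $(X,g^+)$ is not the hyperbolic space.
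If $A$ vanishes to an order $d>k$ at some point, then $\cd$ takes a negative value.
\end{prop}
\begin{proof}
Write $g=g^+$. Take $U$ from Proposition \ref{prop_mass} and a cut-off function $\chi=\chi_{r_1}$ supported where $U=\Gamma$. Define
\[U^\delta=U+\chi\big(\delta^{-k}W_\delta-\Gamma\big),\qquad V^\delta=\rho^{2k}\big(\chi\delta^{-2k}\cv_\delta+(1-\chi)c_*U^2\big).\]
Then $U^\delta\in H^1$, $V^\delta\ge0$, and $V^\delta\to c_*u^2$ pointwise. For $g'=g$ or $g'=g_r$, put
\[\mathcal I^\delta_{g'}=\ce_{g'}(U^\delta)+\int_XV^\delta\cR_{g'}dv_{g'}-\delta^{-2k}\int_{\hs}t^m|\nabla W|^2.\]
Since $\int_M|U^\delta|^{p+1}\ge\delta^{-N}\int w^{p+1}-C$, we have
\[\cd(U^\delta)\le\mathcal I_g^\delta-\int_XV^\delta\cR\,dv_g+C\delta^{2s}.\]
Let $\delta<r<r_1/2$. Lemma \ref{lemma_mult} applied to $\chi_rA$, together with \eqref{eq_rem} and \eqref{eq_decay}, gives
\[\big|\mathcal I^\delta_g-\mathcal I^\delta_{g_r}\big|\le C\delta^{-2k}\int_{B^+_{2r}}|z|^{2d}\omega(W_\delta)\le Cr^{2d-2k}.\]
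The metric $g_r$ is hyperbolic in $B_r^+$, so the integrals over $B_r^+$ cancel in $\mathcal I^\delta_{g_r}$.
By \eqref{eq_decay}, $\mathcal I^\delta_{g_r}\to\cm_{g_r}(U)$ as $\delta\to0$.
We use Fatou's lemma and then let $r\to0$, to conclude that
\[\limsup_{\delta\to0}\cd(U^\delta)\le\cm_g(U)-c_*\int_X\cR u^2dv_g<0.\qedhere\]
\end{proof}

\section{A ball with two thin handles}\label{sec_handles}
In this section $s>1/2$.

\subsection{The construction}
Let $o_1,\dots,o_4$ be points on a geodesic of $\hy$, in this order, with consecutive distances $L\ge10$.
Remove the open balls of small radius $\ell$ around them.
Call the remaining set $D$, and its four boundary spheres $\Sigma_j$.
We glue $\Sigma_1$ to $\Sigma_3$ and $\Sigma_2$ to $\Sigma_4$ as follows.
Around each $o_j$ use the coordinate $\xi$ of the ball model centered there, so that $\Sigma_j=\{|\xi|=\varepsilon\}$ with $\varepsilon=\tanh(\ell/2)$.
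The annuli $\{\varepsilon/3<|\xi|<3\varepsilon\}$ around $o_j$ and $o_{j+2}$ are identified by the map $\xi\mapsto\xi^*$, which is the inversion $\varepsilon^2\xi/|\xi|^2$ followed by a reflection.

This gives a conformally flat manifold $X$, which is not simply connected and whose boundary is the round sphere.
Let $g_0$ be its singular Yamabe metric.
Outside the four balls $\{|\xi|\le\varepsilon/3\}$, its pull-back is $f^{4/(N-1)}g_\hy$, where $f$ solves \eqref{eq_sy} with $\cR_g=0$.
By Subsection \ref{subsec_sy}, $f$ is smooth up to $M$ and $f=1+O(\rho^{N+1})$.

\begin{lemma}\label{lemma_f}
We have $f\ge1$. On the annuli $\{1/2\le\mathrm{dist}(o_j,\cdot)\le1\}$ we have $f\ge1+c\ell^{N-1}$, where $c$ depends only on $N$.
\end{lemma}
\begin{proof}
For $\varepsilon/3<|\xi|\le\varepsilon$, the gluing gives
\[f(\xi)=\Big(\frac{\varepsilon}{|\xi|}\Big)^{N-1}\Big(\frac{1-|\xi|^2}{1-|\xi^*|^2}\Big)^{\frac{N-1}{2}}f(\xi^*)\ge\Big(\frac{\varepsilon}{|\xi|}\Big)^{N-1}f(\xi^*).\]
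So if $\inf f<1$, the infimum is attained at a point of $D$, which is an interior minimum. This contradicts \eqref{eq_sy}.
Thus $f\ge1$, and $f\ge2$ on $\{|\xi|=\varepsilon/2\}$.

Where $f\le2$, we have $\Delta f\le C_0(f-1)$ with $C_0=C_0(N)$.
Let $G_0$ be the Dirichlet Green function of $-\Delta+C_0$ on $\{|\xi|<3/4\}$ with pole $o_j$, divided by its value on $\{|\xi|=\varepsilon/2\}$.
On $\{\varepsilon/2\le|\xi|\le3/4\}$ we have $G_0\le1$, so $f-1-G_0$ has no negative minimum there.
Hence $f-1\ge G_0\ge c\varepsilon^{N-1}$ for $\varepsilon\le|\xi|\le1/2$, and this region contains the annulus in the statement.
\end{proof}

\subsection{The trace inequality with a remainder}
Fix a representative $\hh$ of the round conformal class, and a cut-off function $\chi_M$ which equals $1$ near $M$ and is supported in a collar.
For $y\in\hy$ put
\[U_y=\chi_M\rho^{-k}f^{-1}\Phi_y,\qquad\delta(y)=e^{-\mathrm{dist}(o_1,y)}.\]
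When $y$ approaches a point of $M$, the function $U_y$ is a bubble concentrating at that point, at a scale comparable to $\delta(y)$. Define
\[\cn(U)=\inf_{\alpha\in\mr,\ y\in\hy}\big(\|U-\alpha U_y\|^2+\alpha^2\delta(y)^{2k}\big).\]
On compact subsets of $X$ we have $U_y\le C\delta(y)^k$. Therefore $\cn(U)>0$ unless $U=0$.

\begin{prop}\label{prop_remainder}
If $L$ is large and then $\ell$ is small, $g_0$ satisfies \eqref{eq_spec} and
\[\cd_{g_0}(U)\ge c\,\cn(U)\quad\text{for all }U\in H^1.\]
\end{prop}
\begin{proof}
We may assume that $U$ is smooth, as $\cn^{1/2}$ is Lipschitz continuous.
Let $v=f\rho^kU$ on $D$. Its values on $\Sigma_j$ and $\Sigma_{j+2}$ agree.
Let $u_0$ solve $\Delta u_0+\lambda u_0=0$ on all of $\hy$ with the same boundary data as $v$.
Then $\psi=v-u_0$ is $O(\rho^{k+1})$ together with its gradient, so both are in $L^2(D)$. Put
\[a_j=u_0(o_j),\qquad\mathsf M=\max_j\sup_{\mathrm{dist}(o_j,\cdot)\le2}|u_0|.\]
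All integrals below are hyperbolic, and $o(1)$ refers to $\ell\to0$ with $L$ fixed.

\medskip\noindent\textsc{Step 1.}
The mean curvatures of $\Sigma_j$ and $\Sigma_{j+2}$ in $(D,g_0)$ are opposite.
Hence the radial derivatives of $\log f$ at identified points add up to $-(N-1)\coth\ell$.
Integrate \eqref{eq_conf} over $D$, substitute $v=u_0+\psi$, and integrate the cross term by parts.
It gives no contribution at $M$. Since $|\nabla u_0|\le C\mathsf M$ in the removed balls, we get
\begin{multline}\label{eq_split}
\ce_{g_0}(U)=\ce_\hy[u_0]+\int_D\big(|\nabla\psi|^2-\lambda\psi^2\big)+\int_Dqv^2\\
-\sum_{j=1}^2\int_{\Sigma_j}\Big(\frac{N-1}{\ell}v^2+O(v^2+\mathsf M^2)\Big),
\end{multline}
where $q=(s^2-\frac14)(f^{4/(N-1)}-1)\ge0$.

\medskip\noindent\textsc{Step 2.}
Let $G_1$ be the sum of the four positive Green functions of $-\Delta-N^2/4$ with poles $o_j$.
On $\pa D$ we have $\pa_\nu\log G_1=(1+o(1))(N-1)/\ell$.
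Expanding $\int_DG_1^2|\nabla(\psi/G_1)|^2\ge0$ gives
\[\int_D\big(|\nabla\psi|^2-\lambda\psi^2\big)\ge s^2\int_D\psi^2+(1-o(1))\frac{N-1}{\ell}\sum_{j=1}^4\int_{\Sigma_j}\psi^2.\]
On $\Sigma_j$ we have $\psi=v-a_j+O(\ell\mathsf M)$. For each handle we use the identity
\[(v-a_j)^2+(v-a_{j+2})^2-v^2=(v-a_j-a_{j+2})^2-2a_ja_{j+2}.\]
The mean of $u_0$ on the sphere of radius $r$ about $o_j$ is $a_j\Phi(r)/\Phi(0)$.
So Lemma \ref{lemma_f} and the inequality $v^2\ge u_0^2/2-\psi^2$ give
\[\int_Dqv^2\ge\ell^{N-1}\Big(c_1\sum_{j=1}^4a_j^2-C\int_D\psi^2\Big).\]
Inserting these estimates in \eqref{eq_split}, we obtain
\begin{multline}\label{eq_lower}
\cd_{g_0}(U)\ge\cd_\hy[u_0]+\frac{s^2}{2}\int_D\psi^2+\frac{N-1}{2\ell}\sum_{j=1}^2\int_{\Sigma_j}(v-a_j-a_{j+2})^2\\
+\ell^{N-1}\big(\mathcal Q(u_0)-o(1)\mathsf M^2\big).
\end{multline}
Here
\[\mathcal Q(u_0)=c_1\sum_{j=1}^4a_j^2-C_1\big(|a_1a_3|+|a_2a_4|\big),\]
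and the constants $c_1,C_1>0$ depend only on $N$ and $s$.

\medskip\noindent\textsc{Step 3.}
We show that $\mathcal Q$ is positive on bubbles; this is the reason for interlacing the handles.
Parametrize the geodesic by arc length so that $o_j$ is at $jL$.
If $y$ is at distance $r$ from the geodesic and projects to the point $\theta$, then
\[\cosh\mathrm{dist}(y,o_j)=\cosh r\,\cosh(jL-\theta).\]
So $\Phi_y(o_j)$ is comparable to $e^{-kr-k|jL-\theta|}$, uniformly in $L$. For $j=1,2$ and every $\theta$,
\[|jL-\theta|+|(j+2)L-\theta|\ge L+2\min_{1\le i\le4}|iL-\theta|.\]
Therefore $\Phi_y(o_j)\Phi_y(o_{j+2})\le Ce^{-kL}\max_i\Phi_y(o_i)^2$.
We fix $L$ so large that $\mathcal Q(\Phi_y)\ge c\,\delta(y)^{2k}$ for all $y$.

\medskip\noindent\textsc{Step 4.}
Decompose $u_0=\alpha\Phi_y+u_1$ as in \eqref{eq_CFW}.
On the four balls of radius $2$ we have $\Phi_y\le C\delta(y)^k$ and $u_1^2\le C\ce_\hy[u_1]$.
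Young's inequality then gives, for small $\ell$,
\[\mathcal Q(u_0)-o(1)\mathsf M^2\ge c\,\alpha^2\delta(y)^{2k}-C\cd_\hy[u_0].\]
We fix $\ell$ so small that the last term is absorbed in \eqref{eq_lower}. From now on, constants may depend on $\ell$.
We conclude that $C\cd_{g_0}(U)$ bounds each of
\[\ce_\hy[u_1],\qquad\alpha^2\delta(y)^{2k},\qquad\mathsf M^2,\qquad\int_D\psi^2,\qquad\int_{\Sigma_j}v^2.\]
By \eqref{eq_split}, it also bounds $\int_D|\nabla\psi|^2$. Since
\[U-\alpha U_y=\rho^{-k}f^{-1}\big(u_1+\psi+\alpha(1-\chi_M)\Phi_y\big)\quad\text{on }D,\]
the inequality follows.
If $U$ has compact support in $X$, then $u_0=0$ and \eqref{eq_lower} gives $\ce_{g_0}(U)\ge c\int_Xu^2dv_{g_0}$. This is \eqref{eq_spec}.
\end{proof}

\section{Conclusion of the proof of Theorems \ref{thm_1}--\ref{thm_3} and some remarks}
\begin{proof}[Proof of Theorem \ref{thm_1}]
On the hyperbolic space the invariant is attained by the round metric.
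Otherwise, by Proposition \ref{prop_known}, we may assume that $\ce$ is coercive, and we must show that $\cd$ takes a negative value.
Note that $k$ is not an integer.

If $N=2$, then $k<1$, and Proposition \ref{prop_global} applies at any point with $d=1$.
Let $N\ge3$, so that $k>1$.
If $\pa_\rho h_\rho\ne0$ at some point of $M$ for some representative $\hh$, Proposition \ref{prop_local} applies there with $d=1$.
We may therefore assume that $\pa_\rho h_\rho=0$ on $M$ for every $\hh$.
Then $A$ vanishes to order $2$ at every point.
For $N=3,4$ we have $k<2$, and Proposition \ref{prop_global} applies.

Let $N\ge5$, so that $k>2$.
If the Weyl tensor of $M$ is nonzero at some point $\sigma$, choose $\hh$ with $\Ric_{\hh}(\sigma)=0$.
Then $A=t^2T+A^{\mathsf W}+o(|z|^2)$ with $A^{\mathsf W}\ne0$, and Proposition \ref{prop_local} applies with $d=2$.

Otherwise choose $\hh$ flat on an open set $O$.
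Suppose that $\pa^d_\rho h_\rho|_{\rho=0}\not\equiv0$ on $O$ for some integer $1\le d<k$.
Take the least such $d$, and a point of $O$ where this derivative is nonzero.
There $A=t^dT+o(|z|^d)$ with $T\ne0$, and Proposition \ref{prop_local} applies.
If there is no such $d$, then $A$ vanishes to order $\lfloor k\rfloor+1$ at the points of $O$, and Proposition \ref{prop_global} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_2}]
Take the manifold $(X,g_0)$ of Proposition \ref{prop_remainder}.
We have $\cd_{g_0}(U)>0$ for every $U\ne0$.
Since $\mu^s(M)\le\mu^s(S^N)$ always holds, the two invariants are equal and there is no minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_3}]
We perturb $(X,g_0)$.
Take $\hh$ flat on an open set $O$, and let $A_0$ be the matrix which describes $g_0$ over $O$ as in Subsection \ref{subsec_lag}.
Choose disjoint open balls $\Omega_j\subset O$ with centers $\sigma_j$, shrinking to a point of $O$.
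Let $B_j\subset\overline X$ be the closed half ball with center $\sigma_j$ and half the radius of $\Omega_j$.
Fix smooth functions $\beta_j$ and $0\le b_j\le1$ supported in $B_j$, with $\beta_j(\sigma_j)=1$ and $b_j=1$ on the support of $\beta_j$.

\medskip\noindent\textsc{Step 1.}
Fix a trace-free symmetric matrix $T\ne0$, and let $g_1$ be the metric obtained on replacing $A_0$ by
\[A_0+\sum_j\ep_j\,t\,\beta_jT.\]
The numbers $\ep_j>0$ will be small, and will decrease so fast that $\rho^2g_1$ is smooth and $C^2$-close to $\rho^2g_0$.
Constants $C_j$ may depend on $j$, but not on these numbers.
The volume form and $E(\rho)$ are unchanged, and $|\cR_{g_1}|\le\sum C_j\ep_jb_j^Nt^2$.
Let $g=f_1^{4/(N-1)}g_1$ be the singular Yamabe metric of $g_1$.

We estimate $f_1$ with barriers.
Let $\Lambda_0$ be a smooth, concave and nondecreasing function of $\rho^N$, equal to $\rho^N$ near $M$ and constant outside a thin collar.
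Since $\Delta_{g_1}\rho^N=O(\rho^{N+1})$, we have $(-\Delta_{g_1}+N)\Lambda_0\ge\Lambda_0$. By Young's inequality,
\[(-\Delta_{g_1}+N)(b_j^Nt^2)\ge t^2\big((3N-4)b_j^N-C_jtb_j^{N-1}-C_jt^2b_j^{N-2}\big)\ge b_j^Nt^2-C_j\Lambda_0.\]
So a suitable sum $\Lambda=\sum\ep_j(C_jb_j^Nt^2+C_j'\Lambda_0)$ satisfies $(-\Delta_{g_1}+N)\Lambda\ge|\cR_{g_1}|$.
The derivative at $f=1$ of the last term in \eqref{eq_sy} is $N+1$.
Hence, when $\Lambda$ is small, $1+\Lambda$ is a supersolution and $1-\Lambda$ is a subsolution of \eqref{eq_sy}.
By uniqueness, $|f_1-1|\le\Lambda=O(\rho^2)$.

We represent a function $u$ on $(X,g)$ by $U=\rho^{-k}f_1u$, which does not affect its boundary data. Then \eqref{eq_conf} gives
\begin{equation}\label{eq_pert}
\begin{gathered}
|\ce_g(U)-\ce_{g_0}(U)|\le\sum_jC_j\ep_j\mathcal P_j(U),\\
\mathcal P_j(U)=\int_{B_j}t^m\big(|\nabla U|^2+U^2\big)dz+\int_X\rho^{m+N-2}U^2dv_{\bg}.
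\end{gathered}
\end{equation}

\medskip\noindent\textsc{Step 2.}
Let $\mathcal C_j$ be the open cone of all $U\in H^1$ with $\int_{\Omega_j}|U|^{p+1}>\frac34\int_M|U|^{p+1}$.
We claim that
\begin{equation}\label{eq_claim}
\mathcal P_j(U)\le C_j\,\cn(U)\quad\text{for }U\notin\mathcal C_j.
\end{equation}
Choose $(\alpha,y)$ which realizes $\cn(U)$ up to a factor $2$. It suffices to bound $\alpha^2\mathcal P_j(U_y)$.
There is a neighborhood of $B_j\cap M$ in the closed ball $\overline\hy$ such that, for $y$ in it, $\Omega_j$ carries at least $9/10$ of $\int_MU_y^{p+1}$.
For such $y$, the condition $U\notin\mathcal C_j$ forces $\|U-\alpha U_y\|_{L^{p+1}(M)}\ge c|\alpha|$, and we use $\mathcal P_j(U_y)\le C$.

For all other $y$ we have $\mathcal P_j(U_y)\le C_j\delta(y)^{2k}$.
For the first integral in $\mathcal P_j$ this follows from \eqref{eq_decay}, since the bubble can only concentrate away from $B_j$.
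For the second it follows from $W_\delta\le C\delta^k\Gamma$, since $t^{m+N-2}\Gamma^2$ is integrable near the origin.
This proves \eqref{eq_claim}.

By \eqref{eq_pert}, \eqref{eq_claim} and Proposition \ref{prop_remainder}, we can choose the $\ep_j$ so small that
\begin{equation}\label{eq_two}
\cd_g\ge0\ \text{ outside }\bigcup_j\mathcal C_j,\qquad\ce_g\ge(3/4)^{2s/N}\ce_{g_0}\ \text{ on }H^1.
\end{equation}
In particular, $g$ satisfies \eqref{eq_spec} and $\ce_g$ is coercive.

\medskip\noindent\textsc{Step 3.}
Let $S_j=\inf\{\ce_g(U):U\in\mathcal C_j,\ \|U\|_{L^{p+1}(M)}=1\}$.
Since $f_1=1+O(\rho^2)$, the matrix which describes $g$ at $\sigma_j$ is $\ep_jtT+O(|z|^2)$.
As $N\ge4$, we have $k>1$. Proposition \ref{prop_local} with $d=1$ and \eqref{eq_two} give
\[(3/4)^{2s/N}S\le S_j<S.\]
Let $U$ be the weak limit of a nonnegative minimizing sequence, and put $\theta=\int_MU^{p+1}$.
By the Brezis--Lieb lemma and Proposition \ref{prop_known},
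\begin{equation}\label{eq_BL}
S>S_j\ge\ce_g(U)+S(1-\theta)^{2k/N}.
\end{equation}
Thus $\ce_g(U)<S\theta$.
This implies $\cd_g(U)<0$, and also $\theta>3/4$ by the second part of \eqref{eq_two}.
By the first part, $U\in\mathcal C_i$ for some $i$.
Since $\int_{M\setminus\Omega_j}U^{p+1}\le1/4$, we must have $i=j$.
Hence $\ce_g(U)\ge S_j\theta^{2k/N}$, and \eqref{eq_BL} forces $\theta=1$.

So $U$ minimizes the Yamabe quotient in the open cone $\mathcal C_j$.
The function $u_j=(\kappa_sS_j)^{1/(p-1)}U|_M$ therefore solves \eqref{eq_yamabe} with $c=1$, and its quotient is $\kappa_sS_j<\mu^s(S^N)$.
Finally, $\int_{\Omega_j}u_j^{p+1}$ is bounded away from $0$, while the volume of $\Omega_j$ tends to $0$.
Hence $\max_Mu_j\to\infty$.
\end{proof}

We close with some remarks and questions.

First, Proposition \ref{prop_local} holds on both sides of $s=1/2$, so the failure in Theorem \ref{thm_2} is a global effect.
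The threshold appears through the sign of $m$ in \eqref{eq_square} and the sign of $s^2-1/4$ in \eqref{eq_conf}.

Second, our examples are not Einstein, so they have no bearing on the conjecture of \cite{KMW1}.
We do not know whether Theorem \ref{thm_3} holds for $N=2,3$.
There $k<1$, and the second fundamental form no longer dominates the mass.

Finally, for $s<1/2$ it is natural to ask in which dimensions \eqref{eq_scal} implies compactness of the whole solution set.
Lemma \ref{lemma_mult} and Proposition \ref{prop_mass} may be useful for this question.

\appendix
\section{Proof of Lemma \ref{lemma_band}}\label{sec_app}
We use the following width inequality: \emph{if an over-torical band of any dimension has scalar curvature at least $R_0>0$, then the distance between $\pa_-Y$ and $\pa_+Y$ is at most $2\pi/\sqrt{R_0}$.}
It is due to Gromov \cite[Section 2]{Gr}, whose proof depends on \cite{SY2} in dimensions above $8$.
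It also follows, on passing to the $\mathbb Z^n$-cover, from the cube inequality proved in all dimensions by Bi \cite[Theorem 1.1]{Bi}.
The reduction below uses the regularized Jang equation of Schoen and Yau \cite{SY1}; see \cite{BW} for its use in high dimensions.

Suppose that $g$ and $\fh$ exist. We may assume that $Y$ is oriented.
Extend $g$ and $\fh$ to a closed manifold $\widetilde Y$ containing $Y$.
Let $\mathsf d$ be the signed distance to $\pa_+Y$, positive outside $Y$.
For small $d_0,\theta_0,R_0>0$ we have $\Delta\mathsf d>\fh+2\theta_0$ on $\{|\mathsf d|\le d_0\}$ and
\begin{equation}\label{eq_margin}
R_g+\frac{N+1}{N}\big(\fh^2-2\theta_0|\fh|\big)-2|\nabla\fh|\ge R_0\quad\text{in }Y.
\end{equation}
We decrease $\fh$ outside $Y$ so that $\fh\le-C_0$ on $\{d_0/2\le\mathsf d\le3d_0/2\}$, where $C_0$ is large.
Near $\pa_-Y$ we make the same arrangements for $-\fh$.

Write $\mathsf w=\nabla F/\sqrt{1+|\nabla F|^2}$. For each $\ep>0$, the equation
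\[\dv\mathsf w=\fh\Big(1+\frac{1}{N(1+|\nabla F|^2)}\Big)+\ep F\]
has a smooth solution on $\widetilde Y$.
It is the regularized Jang equation for the tensor $K=\fh g/N$.
As in \cite{SY1}, the maximum principle bounds $\ep|F|$ by $2\sup|\fh|$ and $\ep|\nabla F|$ by a constant, and the continuity method applies.
Put $\Theta=\ep F$.

\medskip\noindent\emph{Step 1: The values of $\Theta$ on $\pa Y$.}
On $\{|\mathsf d-d_0|<d_0/2\}$, compare $F$ with
\[\theta_0/\ep+\log\cos\big(\pi(\mathsf d-d_0)/d_0\big).\]
This function tends to $-\infty$ at the ends, and the mean curvature of its graph is bounded independently of $\ep$ and $C_0$.
For large $C_0$, the maximum principle gives $\Theta\ge\theta_0$ on $\{\mathsf d=d_0\}$.

Next take a function $\eta$ on $[-d_0,d_0]$ with $\eta'>0$, $\eta(-d_0)<-2\sup|\fh|$, $\eta(0)>3\theta_0/4$ and $\eta(d_0)=\theta_0$.
At a positive maximum of $\eta(\mathsf d)/\ep-F$, the equation would give $\Delta\mathsf d\le\fh+\theta_0+o(1)$ as $\ep\to0$, which is false.
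So $\Theta>3\theta_0/4$ on $\pa_+Y$ for small $\ep$.
In the same way, $\Theta<-3\theta_0/4$ on $\pa_-Y$.

\medskip\noindent\emph{Step 2: A wide band.}
Let $\tilde g=g+dF\otimes dF$, and let $\Pi$ be the second fundamental form of the graph of $F$.
The Schoen--Yau identity (\cite{SY1}; see \cite{BK} for arbitrary graphs) states that, for a certain vector field $\Xi$,
\begin{multline*}
R_{\tilde g}=R_g+\frac{N+1}{N}\big(\fh^2+2\fh\Theta\big)+2\langle\nabla\fh,\mathsf w\rangle+\Theta^2+2\langle\nabla\Theta,\mathsf w\rangle\\
+|\Pi-K|^2_{\tilde g}+2|\Xi|^2_{\tilde g}-2\dv_{\tilde g}\Xi.
\end{multline*}
Here $\langle\nabla\Theta,\mathsf w\rangle\ge0$.
By \eqref{eq_margin}, we have $R_{\tilde g}\ge R_0+2|\Xi|^2_{\tilde g}-2\dv_{\tilde g}\Xi$ on $Y\cap\{|\Theta|\le\theta_0\}$.

Choose $\theta_0/4<\theta_1<\theta_2<3\theta_0/4$ such that $\pm\theta_1$ and $\pm\theta_2$ are regular values of $\Theta$, and put $Y_i=Y\cap\{|\Theta|\le\theta_i\}$.
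On each component of $Y_2$, the first Dirichlet eigenvalue of $-2\Delta_{\tilde g}+R_{\tilde g}$ is at least $R_0$.
Let $\varphi>0$ be the eigenfunction.
The metric $\tilde g+\varphi^2d\vartheta^2$ on $Y_1\times S^1$ has scalar curvature at least $R_0$.

By Step 1, the level set $Y\cap\{\Theta=-\theta_1\}$ is homologous to $\pa_-Y$.
So some component of $Y_1\times S^1$ is an over-torical band.
Since $|\nabla F|_{\tilde g}<1$, its width is at least $2\theta_1/\ep$.
For small $\ep$ this contradicts the width inequality. \qed

\end{document}
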